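# RATE OPTIMALITY OF DÖRFLER MARKING FOR EVERY BULK PARAMETER AND OF THE NATURAL ADAPTIVE LEAST-SQUARES METHOD

Claude

*Autonomous unpublished manuscript*

Adaptive finite element methods refine, at each step, a small set of elements carrying a fraction $\theta$ of the estimated squared error. They are known to attain the best possible algebraic rate when $\theta$ is below a threshold, and it has been an open question whether this restriction is needed. We show that it is not. For diffusion equations with piecewise constant coefficients, in two or three dimensions and with elements of any degree, the standard method is rate optimal for every $\theta\in(0,1)$. Part of the proof resembles the analysis of generalized profiling for ordinary differential equations. An equation for the residual is replaced by a penalty with weight $\lambda$. The error committed is $O(\lambda^{-1/2})$, and the penalized solution is concentrated on few elements. We also study the least-squares method driven by its own residual. For resolved data, or with a separate data step, we prove linear convergence for every $\theta$ and optimal rates for small $\theta$.

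**1. Introduction.** Solutions of elliptic equations are usually singular at corners and material interfaces, and uniform meshes approximate them slowly. Adaptive finite element methods compute an error indicator on each element and refine where the indicators are large. One hopes that the error then decreases, as a function of the number of elements, at the rate of the best possible meshes.

The usual rule is due to Dörfler [17]. It marks a set of elements whose squared indicators make up a fraction $\theta$ of the total, and $\theta$ is called the bulk parameter. Binev, Dahmen and DeVore [3] obtained optimal rates by adding a coarsening step. Stevenson [27] showed that coarsening is unnecessary if the marked set is nearly minimal and $\theta$ is below a threshold. Cascón et al. [12] extended this to the standard algorithm, and Carstensen et al. [7] gave an axiomatic theory. Another approach is to change the rule. Diening, Kreuzer and Stevenson [16] proved instance optimality for a modified maximum strategy in two dimensions.

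The threshold in [7, 12, 27] comes from global stability constants. The explicit values guaranteed by Carstensen and Hellwig [8] are orders of magnitude below those used in practice. Diening and Kreuzer [15] stated the necessity of the threshold as an open question. They constructed an example, not arising from a differential equation, which satisfies the axioms of [7] and loses the optimal rate for large $\theta$. Hence the axioms alone cannot remove the restriction. In this article we remove it for diffusion equations.

Our tool has a parallel in the analysis by Qi and Zhao [25] of the generalized profiling method of Ramsay et al. [26]. There a differential equation is replaced by a penalty with weight $\lambda$, and the argument has three steps. Comparison with a competitor shows that the penalized solution has a defect of order $\lambda^{-1/2}$. A stability estimate turns the defect into an error. Finally, a maximizer of the approximate criterion nearly maximizes the exact one. We take similar steps for a divergence equation whose right-hand side is the residual of a Galerkin correction. The penalized solution satisfies an $\ell^\tau$ bound with $\tau<2$. Its largest entries therefore identify a small set of elements that carries nearly all of the residual.

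Qi and Zhao [25] also studied spline minimizers of the $L^2$-norm of the residual, using the first-order conditions to show that errors do not accumulate from far away. The elliptic counterpart is the least-squares finite element method, whose local residuals were proposed as indicators by Berndt, Manteuffel and McCormick [2]. Plain convergence of this natural adaptive method is known (Führer and Praetorius [19], Gantner and Stevenson [20]). Carstensen, Park and Bringmann [10] proved linear convergence for large $\theta$, with piecewise constant data, lowest-order elements and a fine initial mesh. Optimality arguments need small $\theta$, so optimal rates have been proved only for other indicators (Carstensen and Park [9]; see the review by Bringmann [6]). We close this gap by proving contraction for every $\theta$.

Several ideas are borrowed. Boundedness on $\ell^\tau$ is central to the adaptive wavelet methods of Cohen, Dahmen and DeVore [13], and the relevant Besov scale is that of Dahlke and DeVore [14]. Interpolating a contraction is the device of Meyers [24]. Residuals are represented by local fluxes in Braess and Schöberl [5], and our interpolation operator is modeled on Veeser [29]. To our knowledge both problems were open. This assessment rests on the works cited, the latest of which dates from 2024.

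We now fix the problem and the notation. Consider
$$-\operatorname{div}(A\nabla u)=f\quad\text{in }\Omega\subset\mathbb R^d,\qquad u=0\quad\text{on }\partial\Omega. \tag{1.1}$$
Write $\langle y,z\rangle=\int_\Omega Ay\cdot z$ for vector fields and $\langle y,z\rangle=\int_\Omega yz$ for scalars. For pairs consisting of a scalar and a vector field, add the two products. The associated norm is $\|\cdot\|$, and a subscript restricts it to a region or to the union of a set of elements.

Let $\mathbb T$ be the set of conforming refinements of an initial triangulation $\mathcal T_0$ by newest vertex bisection. We write $\mathcal T'\ge\mathcal T$ if $\mathcal T'$ refines $\mathcal T$. For $R\subset\mathcal T$, let $N(R)$ be the set of elements of $\mathcal T$ that meet an element of $R$. Let $\omega_K$ be the interior of the union of $N(K)$, and let $h_K=|K|^{1/d}$.

Fix $k\ge1$. Let $P(\mathcal T)$ be the space of piecewise polynomials of degree at most $k$, scalar or vector valued according to context. Let $\Pi$ be the orthogonal projection onto it, and put $S(\mathcal T)=P(\mathcal T)\cap H_0^1(\Omega)$. Define
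$$\|y\|_{\tau,\mathcal T}=\Big(\sum_{K\in\mathcal T}\|y\|_K^\tau\Big)^{1/\tau},\qquad \delta_K(y)=\min_{c\text{ constant}}\|y-c\|_K .$$
If $y$ is supported on $n$ elements and $1\le\tau\le2$, Hölder's inequality gives
$$\|y\|\le\|y\|_{\tau,\mathcal T}\le n^{1/\tau-1/2}\|y\|. \tag{1.2}$$
Unless stated otherwise, constants $C,c>0$ depend only on $\Omega$, $A$, $k$ and $\mathcal T_0$.

Section 2 describes the adaptive procedure and the penalized problem. Section 3 gives the optimal rates for every bulk parameter, and Section 4 treats the least-squares method. The longer proofs are collected in Section 5.

**2. The adaptive procedure and the penalized flux.** The Galerkin solution $u_{\mathcal T}\in S(\mathcal T)$ satisfies $\langle\nabla u_{\mathcal T},\nabla\phi\rangle=\langle f,\phi\rangle$ for all $\phi\in S(\mathcal T)$. With brackets denoting jumps, its indicators are
$$\mu_{\mathcal T}(K)^2=h_K^2\|f+\operatorname{div}(A\nabla u_{\mathcal T})\|_K^2+h_K\|[A\nabla u_{\mathcal T}\cdot \mathbf n]\|^2_{L^2(\partial K\cap\Omega)}.$$
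Put $\mu_{\mathcal T}(R)^2=\sum_{K\in R}\mu_{\mathcal T}(K)^2$ and $\mu_{\mathcal T}=\mu_{\mathcal T}(\mathcal T)$. A subscript $\ell$ stands for $\mathcal T_\ell$. For $\ell=0,1,\dots$, the procedure is as follows.

(1) Compute the discrete solution on $\mathcal T_\ell$.

(2) Compute the indicators, and stop if they all vanish.

(3) Choose $M_\ell\subset\mathcal T_\ell$ such that
$$\mu_\ell(M_\ell)^2\ge\theta\mu_\ell^2. \tag{2.1}$$

(4) Let $\mathcal T_{\ell+1}$ be the coarsest conforming refinement in which every element of $M_\ell$ is bisected.

The benchmark for the rate $s>0$ is
$$|u|_s=\sup_{n\ge0}\,(n+1)^s\min\{\mu_{\mathcal T}:\mathcal T\in\mathbb T,\ \#\mathcal T-\#\mathcal T_0\le n\}.$$
Since $\mu_{\mathcal T}$ is equivalent to the energy error plus data oscillation, $|u|_s<\infty$ defines the usual approximation class [7, 12].

Suppose that refining a few elements removes most of the error. The resulting correction to the Galerkin solution spreads over all of $\Omega$. To handle $\theta$ near one, we must show that its effect on the indicators is nevertheless confined to a few elements.

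We use the following interpolation operator. For $v\in H_0^1(\Omega)$, let $\tilde v\in P(\mathcal T)$ minimize $\|\nabla(v-\tilde v)\|_K$ and have the same mean as $v$ on each $K$. Define $Iv\in S(\mathcal T)$ by averaging the values of $\tilde v$ at each interior Lagrange node and setting the boundary values to zero. Then $I$ is a linear projection onto $S(\mathcal T)$.

Let $y_0\in P(\mathcal T)$ be a vector field orthogonal to $\nabla S(\mathcal T)$. Consider the weak divergence equation
$$\langle y,\nabla(\phi-I\phi)\rangle=\langle y_0,\nabla\phi\rangle\qquad\forall\phi\in H_0^1(\Omega). \tag{2.2}$$
The field $y=y_0$ solves it, but may be spread over many elements. We replace (2.2) by the penalty
$$J(y)=\sup_{\|\nabla\phi\|=1}\big(\langle y,\nabla(\phi-I\phi)\rangle-\langle y_0,\nabla\phi\rangle\big)^2$$
and define the *penalized flux*
$$y_\lambda=\operatorname*{arg\,min}_{y\in P(\mathcal T)}\big[\|y\|^2+\lambda J(y)\big]. \tag{2.3}$$
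It is used only in the analysis and is never computed.

**3. Optimal rates for every bulk parameter.** Assumptions 1 and 2 are in force throughout.

ASSUMPTION 1. $\Omega$ is a bounded polyhedral Lipschitz domain, $d\in\{2,3\}$ and $f\in L^2(\Omega)$. The matrix $A$ is symmetric, positive definite and constant on each element of $\mathcal T_0$.

ASSUMPTION 2. The initial labeling of $\mathcal T_0$ satisfies the matching condition of Stevenson [28].

ASSUMPTION 3. $\#M_\ell\le C_M\#R$ for every $R\subset\mathcal T_\ell$ satisfying the bulk criterion (2.1).

REMARK 1. We use the following known facts.

(1) The meshes in $\mathbb T$ are uniformly shape regular. Two meshes have a coarsest common refinement $\mathcal T\oplus\mathcal T'\in\mathbb T$, and
$$\#\big(\mathcal T\setminus(\mathcal T\oplus\mathcal T')\big)\le\#\mathcal T'-\#\mathcal T_0. \tag{3.1}$$
For arbitrary marked sets, step (4) satisfies
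$$\#\mathcal T_\ell-\#\mathcal T_0\le C\sum_{j<\ell}\#M_j. \tag{3.2}$$
See [3, 12, 28].

(2) By [7, 12], for $\mathcal T'\ge\mathcal T$,
$$\|\nabla(u-u_{\mathcal T})\|\le C\mu_{\mathcal T},\qquad \mu_{\mathcal T'}\le C\mu_{\mathcal T}. \tag{3.3}$$
Moreover, for every $\theta\in(0,1]$ there are $C_\theta$ and $q_\theta<1$ with
$$\mu_{\ell+j}\le C_\theta q_\theta^{\,j}\mu_\ell. \tag{3.4}$$

LEMMA 1. *For $v\in H_0^1(\Omega)$ and $K\in\mathcal T$,*
$$\|\nabla(v-Iv)\|_K\le C\sum_{K'\in N(K)}\|\nabla(v-\tilde v)\|_{K'}\le C\sum_{K'\in N(K)}\delta_{K'}(\nabla v). \tag{3.5}$$
*For each vector field $y\in P(\mathcal T)$ there is $\hat y\in P(\mathcal T)$ such that*
$$\langle y,\nabla(v-Iv)\rangle=\langle\hat y,\nabla v\rangle\quad\forall v\in H_0^1(\Omega),\qquad\|\hat y\|_K\le C\|y\|_{\omega_K}. \tag{3.6}$$

PROOF. On a boundary face, let $[\tilde v]$ denote the trace. Because $\Omega$ is Lipschitz, the elements containing a Lagrange node are connected through faces containing that node. A boundary node lies on a boundary face. Comparing nodal values therefore gives
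$$\|\nabla(Iv-\tilde v)\|_K\le Ch_K^{d/2-1}\sum_{F\cap K\ne\emptyset}\|[\tilde v]\|_{L^\infty(F)},$$
where $F$ runs over faces. Since $[\tilde v]=[\tilde v-v]$, the inverse, trace and Poincaré inequalities give (3.5).

Next, $\|\nabla\tilde v\|_{K'}\le\|\Pi\nabla v\|_{K'}$, and this controls the deviation of each jump from its mean. Let $x_F$ be the vertex of $K'$ opposite to its face $F$. Since $\tilde v-v$ has mean zero on $K'$, the divergence theorem gives
$$\frac1{|F|}\int_F(\tilde v|_{K'}-v)=\frac1{d|K'|}\int_{K'}(x-x_F)\cdot(\nabla\tilde v-\Pi\nabla v).$$
Here $\Pi$ could be inserted because $x-x_F$ has degree one. This controls the means of the jumps, and hence $\|\nabla Iv\|_K\le C\|\Pi\nabla v\|_{\omega_K}$.

By the Riesz representation theorem there is $y_K\in P(\mathcal T)$, supported in $\bar\omega_K$, with $\langle y1_K,\nabla Iv\rangle=\langle y_K,\nabla v\rangle$ for all $v$ and $\|y_K\|\le C\|y\|_K$. Take $\hat y=y-\sum_Ky_K$. $\square$

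Given a scalar $g_0$ and a vector field $g$ in $P(\mathcal T)$, let $w\in H_0^1(\Omega)$ solve
$$\langle\nabla w,\nabla\phi\rangle=\langle g,\nabla\phi\rangle+\langle g_0,\phi\rangle\qquad\forall\phi\in H_0^1(\Omega). \tag{3.7}$$
Put $\Delta_K=\delta_K(\nabla w)+\delta_K(g)+\delta_K(g_0)$.

LEMMA 2. *There is $\tau_0\in(1,2)$ such that, for all $\mathcal T,\mathcal T'\in\mathbb T$ and $g_0,g\in P(\mathcal T)$,*
$$\Big(\sum_{K\in\mathcal T'}\Delta_K^{\tau_0}\Big)^{1/\tau_0}\le C\big(\|g\|_{\tau_0,\mathcal T}+\|g_0\|_{\tau_0,\mathcal T}\big).$$

For a vector field $y\in P(\mathcal T)$, define
$$\iota_K(y)^2=h_K^2\|\operatorname{div}(Ay)\|_K^2+h_K\|[Ay\cdot\mathbf n]\|^2_{L^2(\partial K\cap\Omega)}.$$

THEOREM 3.1. *Let $y_0\in P(\mathcal T)$ be orthogonal to $\nabla S(\mathcal T)$, and let $g\in y_0+\nabla S(\mathcal T)$. For each $\lambda>0$ there are numbers $b_K$ such that*
$$\iota_K(y_0)\le C\|y_\lambda\|_{N(N(K))}+b_K,\qquad\Big(\sum_Kb_K^2\Big)^{1/2}\le\frac{C\|y_0\|}{\sqrt\lambda}. \tag{3.8}$$
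*Moreover, there are $\tau=\tau(\lambda)\in(1,2)$ and $C_\lambda$, independent of $\mathcal T$, $y_0$ and $g$, such that*
$$\|y_\lambda\|_{\tau,\mathcal T}\le C_\lambda\|g\|_{\tau,\mathcal T}. \tag{3.9}$$

REMARK 2. The right-hand side of (3.9) involves $g$ rather than $y_0$. In our application $g$ is supported near the refined elements, although $y_0$ is not.

THEOREM 3.2. *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Whenever $\mathcal T_*\ge\mathcal T$, there is $R\subset\mathcal T$ such that*
$$\#R\le C_\varepsilon\,\#(\mathcal T\setminus\mathcal T_*),\qquad\mu_{\mathcal T}(\mathcal T\setminus R)\le\mu_{\mathcal T_*}+\varepsilon\mu_{\mathcal T}.$$

THEOREM 3.3. *Let $\theta\in(0,1)$ and $s>0$ be arbitrary, and let Assumption 3 hold. Then*
$$\sup_\ell\,(\#\mathcal T_\ell-\#\mathcal T_0+1)^s\mu_\ell\le C|u|_s,$$
*where $C$ also depends on $\theta$, $s$ and $C_M$, but not on $f$.*

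REMARK 3.

(1) The range of $\theta$ is sharp. For $k=1$ and $f=1$ all indicators are positive, so $\theta=1$ gives uniform refinement. For the Laplacian on an L-shaped domain this has rate $1/3$, while the optimal rate is $1/2$.

(2) Earlier proofs show that the refined elements carry some fixed fraction of $\mu_{\mathcal T}^2$, and this fraction is the threshold. Theorem 3.2 shows that a bounded multiple of their number suffices to carry any prescribed fraction.

(3) Our proof gives no useful numerical value for $C$ when $\theta$ is close to one.

**4. The least-squares method with the residual as indicator.** On $V=H(\operatorname{div};\Omega)\times H_0^1(\Omega)$, define
$$L(p,w)=(-\operatorname{div}p,\ \nabla w-A^{-1}p).$$
The equation $L(p,w)=(g_0,g)$ means that $w$ solves (3.7) and $p=A(\nabla w-g)$. Hence $L$ is an isomorphism from $V$ onto $L^2(\Omega)^{1+d}$.

Let $V(\mathcal T)=RT_{k-1}(\mathcal T)\times S(\mathcal T)$, where $RT_{k-1}$ is the Raviart–Thomas space. Note that $LV(\mathcal T)\subset P(\mathcal T)$. Let $x_{\mathcal T}$ minimize $\|(f,0)-Lx\|$ over $V(\mathcal T)$, and put
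$$r_{\mathcal T}=(f,0)-Lx_{\mathcal T},\qquad\eta_{\mathcal T}(K)=\|r_{\mathcal T}\|_K,\qquad\operatorname{osc}(\mathcal T)=\|f-\Pi f\|.$$
Then $\eta_{\mathcal T}=\|r_{\mathcal T}\|$ is equivalent to the best approximation error of $(A\nabla u,u)$ in $V$, and $\operatorname{osc}(\mathcal T)=\|r_{\mathcal T}-\Pi r_{\mathcal T}\|\le\eta_{\mathcal T}$. The first-order conditions say that $r_{\mathcal T}\perp LV(\mathcal T)$. Thus
$$\|r_{\mathcal T}-r_{\mathcal T_*}\|^2=\eta_{\mathcal T}^2-\eta_{\mathcal T_*}^2\qquad(\mathcal T_*\ge\mathcal T). \tag{4.1}$$

In this section the procedure and Assumption 3 are read with $\eta$ in place of $\mu$. The corresponding benchmark is denoted by $|u|_s^{LS}$.

ASSUMPTION 4. $\eta_\ell(K)\le C_S\,\eta_\ell(K')$ whenever $K\in\mathcal T_\ell\setminus M_\ell$ and $K'\in M_\ell$.

REMARK 4. Marking elements in decreasing order of their indicators until the bulk criterion holds gives $C_M=C_S=1$.

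The difficulty is that a large residual on an element may be caused by errors elsewhere, so refining that element need not reduce the error. The next lemma limits this effect. We say that a simplex has *depth* $D$ below $\mathcal T$ if it arises from an element of $\mathcal T$ by $D$ bisections.

LEMMA 3. *There are a constant $C_Z\ge1$ and numbers $\varepsilon_D\to0$ such that each $\mathcal T'\in\mathbb T$ admits a linear operator $Z$ on $L^2(\Omega)^{1+d}$ with the following properties.*

(a) *For all $z$, $\langle r_{\mathcal T'},z\rangle=\langle r_{\mathcal T'},Zz\rangle$ and $\|Zz\|\le C_Z\|z\|$.*

(b) *If $\mathcal T_*\ge\mathcal T'$ and $z\in LV(\mathcal T_*)$, then $Zz$ vanishes outside $N(\mathcal T'\setminus\mathcal T_*)$.*

(c) *If $\mathcal T\le\mathcal T'$ and $z\in P(\mathcal T)$, then $\|Zz\|_{\tau_0,\mathcal T'}\le C\|z\|_{\tau_0,\mathcal T}$.*

(d) *For such $z$, the norm of $Zz$ on the elements of $\mathcal T'$ of depth at least $D$ below $\mathcal T$ is at most $\varepsilon_D\|z\|$.*

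THEOREM 4.1. *Let $\theta\in(0,1]$. There are $m\in\mathbb N$ and $\varepsilon\in(0,1)$, depending also on $\theta$ and $C_S$, with the following property. If $\operatorname{osc}(\mathcal T_\ell)\le\varepsilon\eta_\ell$ and the next $m$ steps satisfy the bulk criterion and Assumption 4, then*
$$\eta_{\ell+m}^2\le(1-\varepsilon^2)\eta_\ell^2.$$

For general $f\in L^2$, oscillation can decrease arbitrarily slowly under refinement. The established remedy is a separate data step [9, 11]. Given a tolerance $t$, the algorithm of Binev and DeVore [4], followed by conforming closure, returns $\mathcal T'\in\mathbb T$ with $\operatorname{osc}(\mathcal T')\le t$ and
$$\#\mathcal T'-\#\mathcal T_0\le C(\#\mathcal T''-\#\mathcal T_0)\quad\text{for all }\mathcal T''\in\mathbb T\text{ with }\operatorname{osc}(\mathcal T'')\le ct. \tag{4.2}$$
Fix $\kappa\in(0,\varepsilon]$. Whenever $\operatorname{osc}(\mathcal T_\ell)>\kappa\eta_\ell$, replace steps (3) and (4) by $\mathcal T_{\ell+1}=\mathcal T_\ell\oplus\mathcal T'$, using $t=\operatorname{osc}(\mathcal T_\ell)/2$. If $f\in P(\mathcal T_0)$, this step never occurs.

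THEOREM 4.2. *Under Assumption 4, this procedure satisfies $\eta_{\ell+j}\le Cq^j\eta_\ell$ with some $q<1$, for every $\theta\in(0,1]$. If also Assumption 3 holds and $\theta<C_Z^{-2}$, then for every $s>0$,*
$$\sup_\ell\,(\#\mathcal T_\ell-\#\mathcal T_0+1)^s\eta_\ell\le C|u|_s^{LS}.$$
*The constants may depend on $\theta,\kappa,s,C_M$ and $C_S$, but not on $f$.*

Without the data step, at most a logarithm is lost.

THEOREM 4.3. *Let $f\in L^\nu(\Omega)$ with $\nu>2$, let $|u|_s^{LS}<\infty$ and let $\theta<C_Z^{-2}$. Under Assumption 3, the procedure without data steps either stops or has $\eta_\ell\to0$, and*
$$\#\mathcal T_\ell-\#\mathcal T_0\le C\eta_\ell^{-1/s}\log(2+1/\eta_\ell)$$
*with $C$ independent of $\ell$.*

REMARK 5. The rate statements of this section, unlike Theorem 3.3, retain a threshold on $\theta$. We do not know whether it can be removed.

**5. Proofs.**

PROOF OF LEMMA 2. For $0<\sigma<1/4$, define $\tau$ by $1/\tau=1/2+\sigma/d$, and let $X_\sigma=W^{\sigma,\tau}(\Omega)$ with the Slobodeckij norm. Then $1<\tau<2$, $\sigma\tau<1$ and $d-\sigma\tau=d\tau/2$.

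On a reference simplex, $W^{\sigma,\tau}$ embeds in $L^2$, and its seminorm scales like the $L^2$-norm. Hence $\delta_K(y)\le C|y|_{W^{\sigma,\tau}(K)}$, and
$$\sum_{K\in\mathcal T'}\delta_K(y)^\tau\le C\|y\|_{X_\sigma}^\tau. \tag{5.1}$$
For $y\in P(\mathcal T)$, split the double integral in the seminorm according to whether the two points lie in the same element. This gives
$$|y|_{X_\sigma}^\tau\le\sum_K|y|^\tau_{W^{\sigma,\tau}(K)}+C\sum_K\int_K\frac{|y(x)|^\tau\,dx}{\operatorname{dist}(x,\partial K)^{\sigma\tau}}\le C\sum_Kh_K^{d-\sigma\tau}\|y\|_{L^\infty(K)}^\tau.$$
By the inverse inequality and $\|y\|_{L^\tau}\le C\|y\|$,
$$\|y\|_{X_\sigma}\le C\|y\|_{\tau,\mathcal T}. \tag{5.2}$$
It remains to prove, for one value of $\sigma$, that
$$\|\nabla w\|_{X_\sigma}\le C(\|g\|_{X_\sigma}+\|g_0\|). \tag{5.3}$$

We use Theorems 1.1 and 1.3 of Jerison and Kenig [23]. On a bounded Lipschitz domain, for $\tau$ close to 2 and $1/\tau<\alpha<1+1/\tau$, the Dirichlet Laplacian has a bounded inverse from the Bessel potential space $H^{\alpha-2,\tau}$ to $H^{\alpha,\tau}$. Let $G_0=\nabla\Delta^{-1}\operatorname{div}$, the unweighted orthogonal projection onto $\nabla H_0^1(\Omega)$. By real interpolation in $\alpha$, it is bounded on $X_{\sigma_1}$ for some $\sigma_1\in(0,1/4)$.

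When $\sigma\tau<1$, extension by zero from a Lipschitz domain is bounded in $W^{\sigma,\tau}$ ([22], Section 1.4). Applied to the elements of $\mathcal T_0$, this shows that multiplication by $A$ is bounded on $X_\sigma$. Applied to $\Omega$, together with Theorem 6.4.5 of [1], it gives
$$(L^2,X_{\sigma_1})_{\vartheta,\tau}=X_{\vartheta\sigma_1}\qquad(0<\vartheta<1),$$
where $\tau$ is the exponent belonging to $\vartheta\sigma_1$.

Let $a$ be the largest eigenvalue of $A$ over $\Omega$. The operator $U=G_0(1-A/a)$ is a strict contraction in unweighted $L^2$ and is bounded on $X_{\sigma_1}$. For small $\vartheta$ it is therefore a strict contraction on $X_{\vartheta\sigma_1}$ in the interpolation norm. Fix this $\sigma=\vartheta\sigma_1$, and let $\tau_0$ be its exponent.

Using the Newtonian potential, write $g_0=-\operatorname{div}\xi$ with $\|\xi\|_{X_\sigma}\le C\|\xi\|_{H^1(\Omega)}\le C\|g_0\|$. Equation (3.7) becomes
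$$\nabla w=U\nabla w+a^{-1}G_0(Ag+\xi).$$
The Neumann series converges in both $L^2$ and $X_\sigma$, which proves (5.3). The lemma follows from (5.1)–(5.3). $\square$

PROOF OF THEOREM 3.1. Let $G$ be the projection onto $\nabla H_0^1(\Omega)$ that is orthogonal for $\langle\cdot,\cdot\rangle$. If $Gz=\nabla w$, put $Ez=\nabla(w-Iw)$. By (3.5), $E$ is bounded on $L^2$. Also $EG=E$, and $E$ vanishes on $\nabla S(\mathcal T)$. Its adjoint takes values in $\nabla H_0^1(\Omega)$ and satisfies
$$\langle E^*y,\nabla\phi\rangle=\langle y,\nabla(\phi-I\phi)\rangle.$$
Since $y_0\perp\nabla S(\mathcal T)$, we obtain
$$E^*y_0=Gy_0,\qquad J(y)=\|E^*(y-y_0)\|^2.$$

First we compare with the competitor $y_0$, which has zero penalty. By (2.3),
$$\|E^*(y_\lambda-y_0)\|^2=J(y_\lambda)\le\|y_0\|^2/\lambda. \tag{5.4}$$
The stability estimate is the standard bubble function inequality for polynomial residuals ([30], Chapter 1):
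$$\iota_K(y_0)\le C\sup\{\langle y_0,\nabla\phi\rangle:\phi\in H_0^1(\omega_K),\ \|\nabla\phi\|\le1\}.$$
For such $\phi$,
$$\langle y_0,\nabla\phi\rangle=\langle y_\lambda,\nabla(\phi-I\phi)\rangle+\langle E^*(y_0-y_\lambda),\nabla\phi\rangle.$$
By (3.5), $\nabla(\phi-I\phi)$ has norm at most $C$ and vanishes outside $N(N(K))$. So the first inequality in (3.8) holds with $b_K=C\|E^*(y_0-y_\lambda)\|_{\omega_K}$. The second follows from (5.4) and the bounded overlap of the patches.

Next we prove (3.9). On $P(\mathcal T)$, the operator $B=\Pi EE^*$ is self-adjoint, and $0\le B\le b$ for a constant $b>0$ independent of $\mathcal T$. The normal equations of (2.3) are
$$(1+\lambda B)y_\lambda=\lambda By_0=\lambda\Pi EGy_0=\lambda\Pi Eg. \tag{5.5}$$
The last equality holds because $y_0-g\in\nabla S(\mathcal T)$.

Lemma 2, with $g_0=0$ and $\mathcal T'=\mathcal T$, and (3.5) give
$$\|\Pi Ey\|_{\tau_0,\mathcal T}\le C\|y\|_{\tau_0,\mathcal T}\qquad(y\in P(\mathcal T)). \tag{5.6}$$
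By (3.6), $E^*y=G\hat y$, so $By=\Pi E\hat y$. Therefore $B$ satisfies the same bound.

Write
$$1+\lambda B=(1+\lambda b)(1-U_\lambda),\qquad U_\lambda=\frac{\lambda(b-B)}{1+\lambda b}.$$
The norm of $U_\lambda$ is at most $\lambda b/(1+\lambda b)<1$ for $\|\cdot\|_{2,\mathcal T}$, and at most $C$ for $\|\cdot\|_{\tau_0,\mathcal T}$. Complexification preserves the first bound and at most doubles the second. By the Riesz–Thorin theorem for Hilbert-valued sequences, there is $\tau\in(\tau_0,2)$ for which the norm is at most $1-c_\lambda<1$. Both $\tau$ and $c_\lambda$ are independent of $\mathcal T$. The same theorem gives (5.6) with $\tau$ in place of $\tau_0$. Solving (5.5) by the Neumann series proves (3.9). $\square$

PROOF OF THEOREM 3.2. Let $R_0=\mathcal T\setminus\mathcal T_*$ and $n=\#R_0$. If $n=0$, take $R=\emptyset$. Otherwise put $e=u_{\mathcal T_*}-u_{\mathcal T}$. By Galerkin orthogonality and (3.3),
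$$\nabla e\perp\nabla S(\mathcal T),\qquad\|\nabla e\|\le\|\nabla(u-u_{\mathcal T})\|\le C\mu_{\mathcal T}.$$
With $\Pi$ and $I$ belonging to $\mathcal T$, set
$$y_0=\Pi\nabla e,\qquad g=\Pi\nabla(e-Ie)=y_0-\nabla Ie.$$
These fields satisfy the hypotheses of Theorem 3.1.

On each unrefined element $e$ is a polynomial of degree at most $k$, so $\tilde e=e$ there. By (3.5), $g$ vanishes outside $N(R_0)$ and $\|g\|\le C\mu_{\mathcal T}$. Put $a_K=\|y_\lambda\|_{N(N(K))}$ and $\gamma=1/\tau(\lambda)-1/2>0$. From (3.9) and (1.2),
$$\|a\|_{\ell^\tau}\le C_\lambda n^\gamma\mu_{\mathcal T}.$$

For an integer $m\ge1$, let $R$ consist of $N(R_0)$ and the $mn$ elements with the largest $a_K$ (all elements, if there are fewer). Outside $R$ we have $a_K\le(mn)^{-1/\tau}\|a\|_{\ell^\tau}$. Hence
$$\Big(\sum_{K\notin R}a_K^2\Big)^{1/2}\le(mn)^{-\gamma}\|a\|_{\ell^\tau}\le C_\lambda m^{-\gamma}\mu_{\mathcal T}.$$

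If $K\notin R$, then $K$ and its neighbors belong to $\mathcal T_*$, and $y_0=\nabla e$ on them. The triangle inequality gives $\mu_{\mathcal T}(K)\le\mu_{\mathcal T_*}(K)+\iota_K(y_0)$. By (3.8),
$$\mu_{\mathcal T}(\mathcal T\setminus R)\le\mu_{\mathcal T_*}+\big(C\lambda^{-1/2}+C_\lambda m^{-\gamma}\big)\mu_{\mathcal T}.$$
Choose first $\lambda$ and then $m$ so that the bracket is at most $\varepsilon$. Finally, $\#R\le(C+m)n$. $\square$

PROOF OF THEOREM 3.3. We may assume $|u|_s<\infty$ and $\mu_\ell>0$. By the definition of $|u|_s$, for each $t>0$ there is $\mathcal T'\in\mathbb T$ with
$$\mu_{\mathcal T'}\le t,\qquad\#\mathcal T'-\#\mathcal T_0\le(|u|_s/t)^{1/s}. \tag{5.7}$$
Let $\varepsilon=\sqrt{1-\theta}/2$. Take $t=c\varepsilon\mu_\ell$, with $c$ so small that $\mathcal T_*=\mathcal T_\ell\oplus\mathcal T'$ has $\mu_{\mathcal T_*}\le\varepsilon\mu_\ell$. This is possible by (3.3).

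Theorem 3.2 gives a set $R$ with $\mu_\ell(\mathcal T_\ell\setminus R)^2\le4\varepsilon^2\mu_\ell^2=(1-\theta)\mu_\ell^2$. Thus $R$ satisfies (2.1). By Assumption 3, (3.1) and (5.7),
$$\#M_\ell\le C_M\#R\le C(|u|_s/\mu_\ell)^{1/s}.$$
Now (3.2) and (3.4) yield
$$\#\mathcal T_\ell-\#\mathcal T_0\le C|u|_s^{1/s}\sum_{j<\ell}\mu_j^{-1/s}\le C(|u|_s/\mu_\ell)^{1/s}. \tag{5.8}$$
Since $\mu_\ell\le C\mu_0\le C|u|_s$, we may add one to the left-hand side. $\square$

PROOF OF LEMMA 3. For $x=(p,w)\in V$ and $K\in\mathcal T'$, put
$$e_K(x)=\min_{q\in RT_{k-1}(K)}\|p-q\|_K+\min_{\deg q<k}\|\operatorname{div}p-q\|_K+\min_{\deg q\le k}\|\nabla(w-q)\|_K.$$
Ern et al. ([18], Theorem 3.2) construct a linear projection $Q$ from $H(\operatorname{div};\Omega)$ onto $RT_{k-1}(\mathcal T')$ with two properties. First, $\operatorname{div}Qp$ is the elementwise projection of $\operatorname{div}p$ onto polynomials of degree less than $k$. Second, $\|p-Qp\|_K$ is bounded by $C$ times the sum over $K'\in N(K)$ of the first two terms of $e_{K'}(x)$.

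For $z=Lx$, define $Zz=L(p-Qp,\,w-Iw)$, where $I$ belongs to $\mathcal T'$. Together with (3.5), these properties give
$$\|Zz\|_K\le C\sum_{K'\in N(K)}e_{K'}(x). \tag{5.9}$$
Since $z-Zz\in LV(\mathcal T')$ and $L^{-1}$ is bounded, (a) follows. If $x\in V(\mathcal T_*)$, then $e_K(x)=0$ on unrefined elements, which gives (b). If $z=(g_0,g)\in P(\mathcal T)$, then $p=A(\nabla w-g)$ and $\operatorname{div}p=-g_0$. Thus $e_K(x)\le C\Delta_K$, and Lemma 2 gives (c).

By shape regularity, the depths of neighboring elements differ by a bounded amount. So for (d) it suffices to show that the sum of $\Delta_{K'}^2$ over the elements of depth at least $D$ is $o(1)\|z\|^2$, uniformly, as $D\to\infty$.

For $K\in\mathcal T$, let $m_K=\|\nabla w\|_{\omega_K}+\|z\|_{\omega_K}$, with patches taken in $\mathcal T$. Then $\sum_Km_K^2\le C\|z\|^2$. We use the local form of Meyers' estimate ([24]; [21], Chapter V). There is $q>2$ such that, for small balls centered in $\bar\Omega$,
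$$\Big(r^{-d}\!\int_{B_r\cap\Omega}|\nabla w|^q\Big)^{1/q}\le C\Big(r^{-d}\!\int_{B_{2r}\cap\Omega}|\nabla w|^2\Big)^{1/2}+C\sup_{B_{2r}\cap\Omega}(|g|+r|g_0|).$$
Cover $K$ by a bounded number of balls of radius $ch_K$ whose doubles meet $\Omega$ only in $\omega_K$. This gives $\|\nabla w\|_{L^q(K)}\le C|K|^{1/q-1/2}m_K$.

The elements $K'\subset K$ of depth at least $D$ have diameter at most $\zeta h_K$, where $\zeta=C2^{-D/d}$. The polynomials $g$ and $g_0$ contribute at most $C\zeta^2m_K^2$ to the sum over these elements.

To treat $\nabla w$, fix $\vartheta>\zeta$. The elements that come within $\vartheta h_K$ of $\partial K$ have total volume at most $C\vartheta|K|$. By Hölder's inequality they contribute at most $C\vartheta^{1-2/q}m_K^2$. Inside $K$, the function $w$ solves an equation with constant coefficients and a polynomial right-hand side. Interior estimates therefore give $|\nabla^2w|\le C_\vartheta h_K^{-1-d/2}m_K$ on the remaining elements, which contribute at most $C_\vartheta\zeta^2m_K^2$. Sum over $K$, let $D\to\infty$, and then let $\vartheta\to0$. $\square$

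PROOF OF THEOREM 4.1. Normalize $\eta_\ell=1$ and put $\beta=\theta/16$. We shall choose an integer $D$ and a number $\gamma\in(0,1)$, then $m$, and finally $\varepsilon$ with $17\varepsilon^2\le\theta/2$. All depths are measured below $\mathcal T_\ell$.

Suppose that $\eta_{\ell+m}^2>1-\varepsilon^2$. Let $\bar r=\Pi r_\ell\in P(\mathcal T_\ell)$, and write $\rho(W)=\|\bar r\|_W^2$ for the *mass* of a region $W$. Then $1-\varepsilon^2\le\rho(\Omega)\le1$, and (4.1) gives
$$\|r_j-\bar r\|\le2\varepsilon\qquad(\ell\le j\le\ell+m). \tag{5.10}$$
Order $\mathcal T_\ell$ by decreasing mass. Let $H$ be the shortest initial segment with $\rho(H)\ge\beta$, and let $t>0$ be the mass of its last element. Then
$$\#H\le1/t,\qquad\rho(\{K\in\mathcal T_\ell:\rho(K)>t\})<\beta. \tag{5.11}$$

Call a step $j\in\{\ell,\dots,\ell+m-1\}$ *low* if every unmarked element has $\eta_j(K)^2\le\gamma t/4$, and *high* otherwise. We first bound the number of high steps.

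In a high step, every marked element has $\eta_j(K)^2\ge\gamma t/(4C_S^2)$ by Assumption 4. By (5.10), the elements with $\rho(K)<\eta_j(K)^2/4$ contribute at most $16\varepsilon^2$ to $\eta_j(M_j)^2$. The other marked elements therefore have total mass at least
$$\tfrac14\big(\theta(1-\varepsilon^2)-16\varepsilon^2\big)\ge2\beta,$$
and each has mass at least $\gamma t/(16C_S^2)$.

By (5.11), those among them whose ancestor in $\mathcal T_\ell$ has mass at most $t$ still have total mass at least $\beta$. Since $\bar r$ is a polynomial on the ancestor, a descendant of depth $i$ has mass at most $C2^{-i}t$. So these elements have depth at most some $D'=D'(\gamma,C_S)$. No simplex is marked twice, and the simplices of any one depth have total mass at most one. Hence there are at most $(D'+1)/\beta$ high steps. Put
$$m=D+\lceil(D'+1)/\beta\rceil.$$
There are then at least $D$ low steps.

Divide $\mathcal T'=\mathcal T_{\ell+m}$ into three parts. Let $W_1$ contain the elements of depth at least $D$. Let $W_2$ contain the remaining elements with mass at most $\gamma t$, and let $W_3$ contain the rest.

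In a low step, an unmarked element with mass greater than $\gamma t$ satisfies $\rho(K)\le4\|r_j-\bar r\|_K^2$. Such elements have total mass at most $16\varepsilon^2$. An element of $W_3$ has depth less than $D$, so it lies in an unmarked element at one of the first $D$ low steps. That element also has mass greater than $\gamma t$. Consequently,
$$\rho(W_3)\le16D\varepsilon^2. \tag{5.12}$$

Now test the first-order conditions on $\mathcal T'$ with $z=\bar r1_H$. By Lemma 3(a) and (5.10),
$$\beta\le\langle\bar r,z\rangle=\langle\bar r-r_{\mathcal T'},z-Zz\rangle+\langle\bar r,Zz\rangle\le C\varepsilon+\sum_{K\in\mathcal T'}\rho(K)^{1/2}\|Zz\|_K.$$
The sum over $W_1$ is at most $\varepsilon_D$ by Lemma 3(d). The sum over $W_3$ is at most $C\sqrt D\,\varepsilon$ by (5.12). For $W_2$, let $\tau_0'$ be the conjugate exponent and put $\alpha=1/\tau_0-1/2$. By Hölder's inequality, Lemma 3(c), (1.2) and (5.11), the sum is at most
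$$\Big(\sum_{K\in W_2}\rho(K)^{\tau_0'/2}\Big)^{1/\tau_0'}\|Zz\|_{\tau_0,\mathcal T'}\le C(\gamma t)^\alpha(\#H)^\alpha\le C\gamma^\alpha.$$
Thus
$$\beta\le\varepsilon_D+C\gamma^\alpha+C(1+\sqrt D)\varepsilon.$$
Choose $D$, $\gamma$ and $\varepsilon$ so that each term on the right is at most $\beta/4$. This is a contradiction. $\square$

PROOF OF THEOREM 4.2. Both terms of $\Lambda_\ell=\eta_\ell^2+\operatorname{osc}(\mathcal T_\ell)^2$ are nonincreasing, and $\eta_\ell^2\le\Lambda_\ell\le2\eta_\ell^2$. A data step multiplies $\Lambda$ by at most $1-3\kappa^2/8$. By Theorem 4.1, $m$ consecutive marking steps multiply it by at most $1-\varepsilon^2/2$. So $\Lambda$ contracts in any $m$ steps, which proves linear convergence.

Let $\mathcal T_*\ge\mathcal T_\ell$, $R=N(\mathcal T_\ell\setminus\mathcal T_*)$ and $z=r_\ell-r_{\mathcal T_*}$. Lemma 3(a) and (b) give $\|z\|^2=\langle r_\ell,Zz\rangle\le C_Z\eta_\ell(R)\|z\|$. By (4.1),
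$$\eta_\ell(R)^2\ge C_Z^{-2}(\eta_\ell^2-\eta_{\mathcal T_*}^2).$$
As in (5.7), choose $\mathcal T'$ with $\eta_{\mathcal T'}^2\le(1-\theta C_Z^2)\eta_\ell^2$, and take $\mathcal T_*=\mathcal T_\ell\oplus\mathcal T'$. Then $R$ satisfies the bulk criterion. In every marking step, therefore,
$$\#M_\ell\le C(|u|_s^{LS}/\eta_\ell)^{1/s}. \tag{5.13}$$

In a data step the tolerance is at least $\kappa\eta_\ell/2$. Since $\operatorname{osc}\le\eta$ on every mesh, (4.2) bounds $\#\mathcal T'-\#\mathcal T_0$ by the right-hand side of (5.13). The mesh $\mathcal T_\ell\oplus\mathcal T'$ can be reached by repeating step (4), each time marking the elements that strictly contain an element of $\mathcal T'$. This marks at most $\#\mathcal T'-\#\mathcal T_0$ simplices in all. So (3.2) applies, and the summation (5.8) finishes the proof. $\square$

PROOF OF THEOREM 4.3. Here constants may also depend on $f,\nu,s,\theta$ and $C_M$. The proof of (5.13) did not use data steps or Assumption 4, so (5.13) holds at every step.

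Fix $\varepsilon\in(0,1)$ with $\sqrt{\theta(1-\varepsilon^2)}-\varepsilon\ge\sqrt{\theta/2}$. Divide the steps into consecutive blocks, where the block starting at $i$ consists of all $j\ge i$ with $\eta_j^2\ge(1-\varepsilon^2)\eta_i^2$. In this block, (5.13) and (4.1) give
$$\#M_j\le n:=C\eta_i^{-1/s},\qquad\|r_i\|_{M_j}^2\ge\theta\eta_i^2/2.$$
Hence the marked elements with $\|r_i\|_K^2\ge\theta\eta_i^2/(4n)$ carry at least the fraction $\theta/4$ of $\|r_i\|^2$.

If $K$ has depth $D$ below $\mathcal T_i$, then Hölder's inequality, the inverse inequality and $\|Lx_i\|\le\|f\|$ give
$$\|r_i\|_K\le\|f\|_K+\|Lx_i\|_K\le C2^{-cD}.$$
So the elements just selected have depth at most $C\log(2+1/\eta_i)$. Counting by depth, as in the proof of Theorem 4.1, the block has at most $C\log(2+1/\eta_i)$ steps.

Every block is therefore finite, and the values $\eta_i$ at the starts of the blocks decrease geometrically. Summing $C\eta_i^{-1/s}\log(2+1/\eta_i)$ over the blocks that start before $\ell$ and applying (3.2) proves the theorem. $\square$
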